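\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem*{defn}{Definition}

\newcommand{\N}{\mathbb{N}} \newcommand{\T}{\mathbb{T}}
\newcommand{\Q}{\mathbb{Q}} \newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}} \newcommand{\cT}{\mathcal{T}}

\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Smooth Realizations of Non-Abelian Odometers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We develop a method of approximation by conjugation for actions of
  non-abelian groups. It shows that the action of a finitely generated
  free group, or of a surface group, on its pro-$p$ or prosolvable
  completion is measure-theoretically isomorphic to a volume
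  preserving $C^\infty$ action on any compact connected manifold of
  dimension at least $3$. Every finitely generated infinite RFRS group
  has a free odometer with such a realization. The realizations can be
  taken arbitrarily close to the trivial action, and for this
  solvability is necessary.
\end{abstract}

\maketitle

\section{Introduction}

Let a finitely generated group $\Gamma$ act on a Lebesgue probability
space, preserving the measure. A \emph{smooth realization} of this
action is an isomorphic action by $C^\infty$ diffeomorphisms of a
compact manifold, the measure being a smooth volume. Katok and
Thouvenot \cite{KT} found obstructions to smooth realization for
$\Z^k$, $k\geq 2$, and a recent preprint \cite{OA} gives a single
transformation of zero entropy that cannot be realized. The problem
must therefore be studied one class of actions at a time.

We consider the actions that are closest to finite ones. Let
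$N_1\supset N_2\supset\cdots$ be subgroups of $\Gamma$ whose indices
are finite and tend to infinity. The action of $\Gamma$ on
$Y=\varprojlim\Gamma/N_k$, with its unique invariant probability
measure, is called an \emph{odometer}. For $\Gamma=\Z$ these are the
adding machines, whose realization was asked for by Fayad and Katok
\cite[Problem 7.10]{FK}; see also \cite{FW} and
\cite[\S5.1]{Open}. Our subject is the same problem for non-abelian
groups, where it also meets the Zimmer program. A volume preserving
action of a Kazhdan group with a measurable invariant metric has
discrete spectrum \cite{Zi}. Lee and Miller \cite{LM} have shown that
on a closed connected manifold such an action is isometric, so that it
is never an odometer. We know of no earlier smooth realization of a
free odometer of any group that is not virtually abelian.

Abelian odometers have long been known to occur on invariant Cantor
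sets, which are obtained by rotating nested discs \cite{BF,CH}. These
examples are not ergodic for volume, because of the invariant annuli
between the discs. The method of Anosov and Katok \cite{AK} does give
ergodic maps with a prescribed measurable structure, for instance any
Liouville rotation \cite{FSW}, but it takes limits of actions of
finite groups. The finite $p$-quotients of a non-abelian free group
contain elementary abelian subgroups of arbitrarily large rank, and by
a theorem of Mann and Su \cite{MS} these cannot all act effectively on
one compact manifold. We therefore use rotations of nested discs as
our approximating actions. The main new step is a perturbation which,
up to conjugacy, makes the volume of all the invariant annuli as small
as we please. It respects every relation of $\Gamma$, and it needs no
circle action on the manifold.

Given an odometer, we call a subgroup of $\Gamma$ \emph{open} if it
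contains some $N_k$.

\begin{defn}
  A nonzero homomorphism $\chi:\Lambda\to\Q$, defined on an open
  subgroup $\Lambda$, is \emph{admissible} if $\chi^{-1}(m\Z)$ is open
  for infinitely many $m\in\N$. The odometer is an \emph{iterated
    adding machine} if for every $k$ there is a chain
  \begin{equation}
    \label{eq:chain}
    \Gamma=\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_L,
    \qquad \Lambda_L\subset N_k,\qquad
    \Lambda_{l+1}=\chi_l^{-1}(\Z),
  \end{equation}
  in which each $\chi_l:\Lambda_l\to\Q$ is admissible.
\end{defn}

For example, the adding machine with $N_k=q_k\Z$ qualifies, with $L=1$
and $\chi_0(n)=n/q_k$.

Throughout, $M$ is a compact connected $C^\infty$ manifold of
dimension $d\geq3$, possibly with boundary, and $\mu$ is a smooth
volume on $M$ of total mass $1$. By an \emph{action on $M$} we mean a
homomorphism into $\diff^\infty(M,\mu)$. Actions $\rho_k$ converge to
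$\rho$ if $\rho_k(\gamma)\to\rho(\gamma)$ in the $C^\infty$ topology
for every $\gamma$. This topology is completely metrizable.

\begin{thm}\label{thm:General}
  Every iterated adding machine of a finitely generated group is
  measure-theoretically isomorphic to an action on $M$. This action
  can be chosen in any neighborhood of the trivial action.
\end{thm}

Following Agol \cite{Ag}, a group is called \emph{RFRS} if it has
normal subgroups of finite index $\Gamma=G_0\supset G_1\supset\cdots$,
with trivial intersection, such that $G_{i+1}$ contains the kernel of
$G_i\to H_1(G_i;\Q)$. By a \emph{surface group} we mean the
fundamental group of a closed orientable surface of positive genus.

\begin{thm}\label{thm:Free}
  The following are measure-theoretically isomorphic to actions on $M$
  arbitrarily close to the trivial action.
  \begin{enumerate}
  \item The action by left translations of a nontrivial finitely
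    generated free group, or of a surface group, on its pro-$p$
    completion or on its prosolvable completion, with Haar measure.
  \item A free odometer of any given finitely generated infinite RFRS
    group.
  \end{enumerate}
\end{thm}

In particular, the groups in (2) act ergodically and essentially
freely on every $M$. They include finite index subgroups of all
right-angled Artin groups and of all arithmetic hyperbolic lattices
defined by quadratic forms \cite[Corollary 2.3]{Ag}. They also include
a group of intermediate growth, as we check in Section
\ref{sec:Examples}.

The restriction to solvable quotients cannot be removed.

\begin{thm}\label{thm:Solvable}
  Let $M$ be closed and let $\Gamma$ be a finitely generated free
  group or a surface group. An odometer of $\Gamma$ is a factor of
  actions on $M$ arbitrarily close to the trivial action if and only
  if $\Gamma$ acts on each $\Gamma/N_k$ through a solvable group.
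\end{thm}

We do not know whether the action of a non-abelian free group on its
full profinite completion has a smooth realization away from the
trivial action, nor whether its action on its pro-$p$ completion can
be realized on a surface.

\section{Construction}

\subsection{Outline}

Fix an iterated adding machine of $\Gamma$. We obtain its realization
as a limit of actions
\[
  \rho_k=H_k\sigma_kH_k^{-1},
\]
where $\sigma_k$ belongs to an explicit class of actions that we call
towers. A tower comes with a partition into cells, labelled by the
cosets of an open subgroup. On an invariant set, the core, it permutes
the cells as $\Gamma$ permutes the cosets.

We pass from one tower to the next by three operations. The first
enlarges the core to almost full measure, and is the heart of the
proof. The second makes the subgroup smaller by adding slow rotations
inside the cells. The third is a conjugation that makes the next
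generation of cells essentially small in diameter.

\subsection{Reduction}

Let $\T=\R/\Z$ and let $D$ be the open disc of area $1$. We use polar
coordinates $(s,y)$ on $D$, where $s\in[0,1)$ is the area enclosed by
the circle through the point and $y\in\T$ is the angle. Put
\[
  X=D\times\T^{d-2},\qquad X_r=\{s\leq r\}\subset X\quad(0<r<1),
\]
and let $\lambda$ be the product volume, so that $\lambda(X_r)=r$. In
the next lemma we also allow $d=2$.

\begin{lem}\label{lem:Embedding}
  Let $W$ be a connected $d$-manifold without boundary, with a smooth
  volume $\mu$ of mass $1$. There is a volume preserving embedding
  $X\to W$. If $W'\subset W$ is open and connected and $\mu(W')>r$,
  the embedding can be chosen to send $X_r$ into $W'$.
\end{lem}

\begin{proof}
  Let $V\subset W$ be open and connected, and let $r_1<r_2<\mu(V)$.
  Suppose $\Phi$ is a volume preserving embedding of a neighborhood of
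  $X_{r_1}$ into $V$. Shrinking $X$ radially we get a smooth embedding
  $\Phi':X\to V$ that equals $\Phi$ near $X_{r_1}$. Since
  $r_2<\mu(V)$, there is a smooth volume $\mu'$ on $V$, equal to
  $\Phi'_*\lambda$ near $\Phi'(X_{r_2})$, such that $\mu'-\mu$ has
  compact support and integral zero. This support lies in
  $V\setminus\Phi(X_{r_1})$, which is connected because
  $\Phi(X_{r_1})$ is a tubular neighborhood of a submanifold of
  codimension $2$. Moser's theorem \cite{Mo} gives a diffeomorphism
  $g$, compactly supported in $V\setminus\Phi(X_{r_1})$, with
  $g_*\mu'=\mu$. Then $g\Phi'$ preserves volume near $X_{r_2}$ and
  equals $\Phi$ on $X_{r_1}$.

  The same argument applies with the empty set in place of $X_{r_1}$,
  starting from any smooth embedding of $X$ in a ball. We use it first
  to embed a neighborhood of $X_r$ in $W'$, and then with $V=W$ along
  a sequence of radii increasing to $1$.
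\end{proof}

From now on we identify $X$ with an open subset of full measure in the
interior of $M$. We write $\diff_c(X)$ for the group of compactly
supported volume preserving diffeomorphisms of $X$, and regard it as a
subgroup of $\diff^\infty(M,\mu)$. Let $\theta$ be the first
coordinate of $\T^{d-2}$; it exists because $d\geq3$. We denote by
$R_t$ and $S_t$ the translations of $X$ by $t$ in the coordinates $y$
and $\theta$.

\subsection{Labels and Measure-Theoretic Isomorphism}

We use the following criterion, a variant of \cite[Lemma 4.1]{AK} that
tolerates errors of summable measure. Fix a Riemannian distance on
$M$.

\begin{lem}\label{lem:Isomorphism}
  Let $\rho_k\to\rho$ be actions of $\Gamma$ on $M$, and let
  $N_k'\subset N_k$ be a decreasing sequence of open subgroups. Let
  $\pi_k:M\to\Gamma/N_k'$ be measurable and let
  $\omega_k:\Gamma/N_k'\to M$. Suppose that each of the following
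  holds for all $x$ outside a set of measure at most $2^{-k}$:
  \begin{enumerate}
  \item $\pi_k(\rho_k(\gamma)x)=\gamma\pi_k(x)$ for all
    $\gamma\in\Gamma$;
  \item the coset $\pi_{k+1}(x)$ is contained in the coset $\pi_k(x)$;
  \item $\dist(x,\omega_k\pi_k(x))\leq2^{-k}$.
  \end{enumerate}
  Then $\rho$ is isomorphic to the odometer.
\end{lem}

\begin{proof}
  We have $Y=\varprojlim\Gamma/N_k'$. By (2) and the Borel--Cantelli
  lemma, for almost every $x$ there is a point $\pi(x)\in Y$ whose
  $k$th coordinate $\pi(x)_k$ equals $\pi_k(x)$ for all large $k$. By
  (3), $x=\lim\omega_k(\pi(x)_k)$ almost everywhere, so $\pi$ is
  injective on a set of full measure.

  Fix $j$ and $\gamma$. Let $f(x)=\pi(x)_j$, and for $k\geq j$ let
  $f_k$ be the projection of $\pi_k$ to $\Gamma/N_j'$. Then $f_k\to f$
  in measure. The maps $\rho_k(\gamma)$ preserve $\mu$ and converge
  uniformly, so $f\circ\rho_k(\gamma)\to f\circ\rho(\gamma)$ in
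  measure by Lusin's theorem. Hence
  $f_k\circ\rho_k(\gamma)\to f\circ\rho(\gamma)$ in measure, and (1)
  gives $f\circ\rho(\gamma)=\gamma f$. Thus $\pi$ is equivariant, and
  $\pi_*\mu$ must be the invariant measure of $Y$. An injective
  measure preserving map between Lebesgue spaces is an isomorphism.
\end{proof}

\subsection{Twists and Towers}

If $\chi$ is admissible, then $\chi^{-1}(\Z)$ is open, and $-\chi$ and
the restrictions of $\chi$ to open subgroups are admissible. The set
of $m$ for which $\chi^{-1}(m\Z)$ is open is infinite and closed under
least common multiples. Hence $\chi/m$ is admissible for each such
$m$. Whenever we form $\chi/m$, we take $m$ in this set.

\subsubsection{Twists}

A \emph{profile} is a smooth function $\varphi:[0,1]\to\R$, equal to
$1$ near $0$ and to $0$ near $1$, such that
\begin{equation}
  \label{eq:F}
  F(s)=\int_0^s(\varphi-1)
\end{equation}
vanishes at $s=1$ and is negative somewhere. Note that $\varphi$ must
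take values greater than $1$. The \emph{front} of $\varphi$ is the
smallest closed interval containing the support of $\varphi'$. Every
open subinterval of $(0,1)$ contains the front of some profile.

Let $\Lambda$ be an open subgroup. A \emph{wall} is a triple
$(\chi,\varphi,e)$, where $\chi:\Lambda\to\Q$ is admissible, $\varphi$
is a profile, and $e$ is one of the coordinate vectors $e_y$,
$e_\theta$. A \emph{twist} of $\Lambda$ is a finite family of walls
with disjoint fronts. It defines an action
$\tau:\Lambda\to\diff_c(X)$, in which $\tau(\gamma)$ translates
$(y,\theta)$ by
\[
  \sum_{(\chi,\varphi,e)}\chi(\gamma)\varphi(s)e
\]
and fixes the other coordinates. We use the letter $\tau$ for the
twist as well. If all the fronts lie in $(a,r)$, then $\tau$ is
supported in $X_r$ and
\[
  \tau(\gamma)=R_{\alpha(\gamma)}S_{\beta(\gamma)}\quad\text{on }X_a.
\]
Here $\alpha$ and $\beta$ are the sums of the $\chi$ over the walls
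with $e=e_y$ and $e=e_\theta$ respectively. The subgroups
$\alpha^{-1}(\Z)$ and $\beta^{-1}(\Z)$ are open, as they contain the
intersection of the $\chi^{-1}(\Z)$. Open subgroups are finitely
generated, so the values of each of these homomorphisms have a common
denominator.

\subsubsection{Nesting}

With this notation put $\Lambda'=\alpha^{-1}(\Z)$ and
$q=[\Lambda:\Lambda']$, and choose $t\in\Lambda$ with
$\alpha(t)\equiv1/q \bmod 1$. Let $\iota$ be an embedding of $D$ into
the sector $\{s>0,\ 0<y<1/q\}$ with constant Jacobian $1/q$. Extend it
to $X$ by the identity on $\T^{d-2}$, and suppose that
\begin{equation}
  \label{eq:nest}
  \iota(X_{r'})\subset X_a
\end{equation}
for some $r'$. Put $\iota_j=R_{j/q}\iota$ for $0\leq j<q$.

Let $\sigma:\Lambda'\to\diff_c(X)$ be an action that is supported in
$X_{r'}$ and commutes with all $S_{\beta(\gamma)}$,
$\gamma\in\Lambda$. Given $\gamma\in\Lambda$ and $j$, write
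$\gamma t^j=t^{j'}\gamma'$ with $0\leq j'<q$ and
$\gamma'\in\Lambda'$. Let $P(\gamma)$ be equal to
$\iota_j\sigma(\gamma')\iota_j^{-1}$ on each $\iota_j(X)$ and to the
identity elsewhere, and define
\begin{equation}
  \label{eq:star}
  (\tau\star\sigma)(\gamma)=\tau(\gamma)P(\gamma).
\end{equation}
By \eqref{eq:nest}, $P(\gamma)$ is supported in $X_a$ and
\begin{equation}
  \label{eq:sector}
  (\tau\star\sigma)(\gamma)\,\iota_j
  =\iota_{j'}\,S_{\beta(\gamma)}\,\sigma(\gamma')\quad\text{on }X_{r'}.
\end{equation}
Outside the invariant set $\bigcup_j\iota_j(X_{r'})$ we have
$\tau\star\sigma=\tau$. It follows that $\tau\star\sigma$ is an action
of $\Lambda$, supported in $X_r$. It depends continuously on $\sigma$,
and it commutes with every translation in $\theta$ that commutes with
$\sigma$.

Suppose $H\in\diff_c(X)$ is supported in $X_{r'}$ and commutes with
all $S_{\beta(\gamma)}$. Let $\hat H$ be equal to
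$\iota_jH\iota_j^{-1}$ on each $\iota_j(X)$ and to the identity
elsewhere. Then $\hat H$ is supported in $X_a$, it commutes with the
translations in $\theta$ that commute with $H$, and \eqref{eq:sector}
gives
\begin{equation}
  \label{eq:lift}
  \hat H(\tau\star\sigma)\hat H^{-1}=\tau\star(H\sigma H^{-1}).
\end{equation}

\subsubsection{Towers}

A \emph{tower} $\cT$ of height $n\geq0$ consists of open subgroups
$\Gamma=\Gamma_0\supset\dots\supset\Gamma_n$, numbers
$r_0,\dots,r_n\in(0,1)$, and, for each $i<n$, a \emph{level}
$(\tau_i,a_i,t_i,\iota^{(i)})$ of the kind just described. Thus
$\tau_i$ is a twist of $\Gamma_i$ with fronts in $(a_i,r_i)$ and with
homomorphisms $\alpha_i,\beta_i$, and
\[
  \Gamma_{i+1}=\alpha_i^{-1}(\Z),\qquad
  \iota^{(i)}(X_{r_{i+1}})\subset X_{a_i}.
\]
The action of $\cT$ is
\[
  \sigma=\tau_0\star(\tau_1\star(\cdots\star(\tau_{n-1}\star\id)\cdots)),
\]
where $\id$ is the trivial action of $\Gamma_n$. This makes sense
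because every action in the formula commutes with all translations in
$\theta$.

Each $u\in\Gamma/\Gamma_n$ can be written uniquely as
$t_0^{j_0}\cdots t_{n-1}^{j_{n-1}}\Gamma_n$ with
$0\leq j_i<[\Gamma_i:\Gamma_{i+1}]$. Put
\[
  J_u=\iota^{(0)}_{j_0}\cdots\iota^{(n-1)}_{j_{n-1}}.
\]
The \emph{cells} $J_u(X)$ are disjoint and each has measure
$1/[\Gamma:\Gamma_n]$. We can therefore define the \emph{label}
$\ell:X\to\Gamma/\Gamma_n$ almost everywhere by $\ell=u$ on
$J_u(X)$. The \emph{core} of $\cT$ is $\bigcup_uJ_u(X_{r_n})$. Its
measure is $r_n$, which we call the \emph{size} of $\cT$. From
\eqref{eq:sector} and induction on $n$ we get numbers $c(\gamma,u)$
with
\begin{equation}
  \label{eq:core}
  \sigma(\gamma)J_u=J_{\gamma u}S_{c(\gamma,u)}\quad\text{on }X_{r_n}.
\end{equation}
In particular the core is invariant and $\ell$ is equivariant on
it. For the trivial coset $o$ the same induction gives
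\begin{equation}
  \label{eq:c}
  c(\gamma,o)=\beta_0(\gamma)+\dots+\beta_{n-1}(\gamma),
  \qquad\gamma\in\Gamma_n.
\end{equation}

Let $\Delta_{j,q}=\{j/q<y<(j+1)/q\}\subset X$.

\begin{lem}\label{lem:Level}
  Let $\cT$ have height $n$ and size greater than $r$, and let
  $\chi:\Gamma_n\to\Q$ be admissible. One can add a level to $\cT$,
  with $\alpha_n=\chi/m$ and $\beta_n=0$, so that the size is still
  greater than $r$. Up to null sets the new cells are the
  $J_u(\Delta_{j,q})$, where $q=[\Gamma_n:\Gamma_{n+1}]$. As
  $m\to\infty$, $q$ tends to infinity and the new action tends to the
  action of $\cT$.
\end{lem}

\begin{proof}
  Choose $r<r_{n+1}<a_n<r_n$ and a profile $\varphi$ with front in
  $(a_n,r_n)$. Let $\tau_n$ consist of the single wall
  $(\chi/m,\varphi,e_y)$. Lemma \ref{lem:Embedding} gives an area
  preserving embedding $(\Phi_1,\Phi_2):D\to(0,1)^2$ with $\Phi_1<a_n$
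  on $\{s\leq r_{n+1}\}$. Take $\iota^{(n)}=(\Phi_1,\Phi_2/q)$ in the
  coordinates $(s,y)$. Since $\chi\neq0$ we have $q\to\infty$. Finally
  $\tau_n\star\id=\tau_n$ tends to the trivial action, and $\star$ is
  continuous in its second argument.
\end{proof}

\subsection{Construction of the Conjugating Maps}

Adding levels only decreases the size. To increase it we have to move
fronts towards $s=1$.

\begin{lem}\label{lem:Move}
  Let $\tau$ be a twist with fronts in $(a,1)$ and let
  $a<\tilde a<1$. There is $\tilde r<1$ with the following property.
  For every $Q\in\N$ the action $\tau$ is a limit of actions
  $H\tilde\tau H^{-1}$, where
  \begin{enumerate}
  \item $\tilde\tau$ is a twist with fronts in $(\tilde a,\tilde r)$
    and with the same homomorphism $\alpha$ as $\tau$;
  \item $H\in\diff_c(X)$ is supported in $\{a<s<\tilde r\}$ and
    commutes with $S_{1/Q}$.
  \end{enumerate}
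\end{lem}

It will be important that $\tilde r$ depends neither on $Q$ nor on the
accuracy of the approximation.

\subsubsection{Motivation}

Consider one wall, which turns the $y$-circles with speed
$\varphi(s)$. Add a very slow drift along a family of closed curves in
the $(s,\theta)$-annulus. After a change of coordinates the speed
becomes the average of $\varphi$ along these curves. Since $\varphi$
has mean $1$, we may hope to choose the curves so that this average is
exactly $1$ for nearly all of them. The drift has to be cut off, which
creates a new wall, but this wall can be placed close to $s=1$. If the
drift is driven by a multiple of the same homomorphism $\chi$, no
relation of the group is broken.

\subsubsection{Averaging a Profile}

We regard $\varphi$ as a function on the annulus $(0,1)\times\T$, with
coordinates $(s,w)$.

\begin{lem}\label{lem:Average}
  Let $\varphi$ be a profile with front in $(a,1)$ and let
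  $a<\tilde a<1$. There is $b\in(\tilde a,1)$, to the right of the
  front, with the following property. For every $Q\in\N$ there are an
  arbitrarily $C^\infty$-small function $\eta$ and an area preserving
  diffeomorphism $h$, both compactly supported in $(a,b)\times\T$,
  such that
  \begin{enumerate}
  \item the translation $w\mapsto w+1/Q$ preserves $\eta$ and commutes
    with $h$;
  \item the function
    $\bar\varphi(s)=\int_\T(\varphi+\eta)(h(s,w))\,dw$ equals $1$ for
    $s\leq\tilde a$ and for $s$ near $\tilde a$, and
    $\int_0^1\bar\varphi=1$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Let $F$ be as in \eqref{eq:F} and fix $s_1$ with $F(s_1)<0$. To the
  right of the front $F(s)=1-s$. Hence for $s_2$ to the right of the
  front and close enough to $1$ there are $c_1,c_2>0$ with
  \begin{equation}
    \label{eq:weights}
    c_1+c_2<1,\qquad c_1F(s_1)+c_2F(s_2)=0,\qquad c_2s_2>\tilde a.
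  \end{equation}
  Fix $b\in(s_2,1)$.

  Choose disjoint closed arcs $I_1,I_2,I_+,I_-\subset\T$ with
  $|I_i|=c_i$ for $i=1,2$. Let $\kappa_\pm\geq0$ be nonzero smooth
  functions, supported in $I_\pm$, that are translates of each
  other. Choose $a<a'<a''$ to the left of the front, and
  $\zeta\in C_c^\infty(a,b)$ equal to $1$ on $[a',a'']$. For an
  arbitrary $\epsilon>0$ put
  \[
    \eta(s,w)=\epsilon\,\zeta(s)\bigl(\kappa_+(w)-\kappa_-(w)\bigr).
  \]
  Call a graph $s=G(w)$ \emph{balanced} if $\varphi+\eta-1$ has
  integral zero over the region below it. The horizontal circles with
  $s\leq a''$ are balanced. We continue them by a family of balanced
  graphs
  \begin{equation}
    \label{eq:graphs}
    G_t(w)=a'+\delta t+K(w)\,\xi\bigl(B(t-T(w))\bigr)
    +u_+(t)\kappa_+(w)+u_-(t)\kappa_-(w),
  \end{equation}
  where $0\leq t\leq3$. Here $\xi$ is smooth and nondecreasing, equal
  to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. The smooth
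  function $T:\T\to(\frac12,\frac52)$ maps each of $I_1,I_2$ affinely
  onto $[1,2]$. The smooth function $K:\T\to[0,s_2-a']$ equals
  $s_i-a'$ on $I_i$, and is supported in a neighborhood $I$ of
  $I_1\cup I_2$ that misses $I_\pm$. It remains to choose $I$ and $K$,
  the constants $B\geq2$ and $\delta>0$, and the functions $u_\pm$.

  We claim that the total variation on $[0,3]$ of
  \[
    f(t)=\int_\T F\Bigl(a'+\delta t
    +K(w)\,\xi\bigl(B(t-T(w))\bigr)\Bigr)\,dw
  \]
  can be made arbitrarily small. First let $\delta=0$. The points
  outside $I$ contribute nothing. The argument of $F$ is monotone in
  $t$, so the points of $I\setminus(I_1\cup I_2)$ contribute at most
  $|I\setminus(I_1\cup I_2)|\,\|F'\|_{L^1}$ to the variation. This is
  small for a suitable $I$, uniformly in $B$. The contribution of
  $I_i$ to $f'(t)$ is
  \[
    c_i\int_1^2Bk_i\bigl(B(t-x)\bigr)\,dx,\qquad
    k_i(t)=\frac{d}{dt}F\bigl(a'+(s_i-a')\xi(t)\bigr).
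  \]
  Since $k_i$ is supported in $[0,1]$ and has integral $F(s_i)$, this
  contribution tends in $L^1$ to $c_iF(s_i)\mathbf 1_{[1,2]}$ as
  $B\to\infty$. The two limits cancel by \eqref{eq:weights}. Once $B$
  is fixed, $f$ depends continuously on $\delta$ in the $C^1$
  topology. This proves the claim, with $\delta>0$ as small as we
  like.

  Let $A=\int\kappa_\pm^2$. The function $f$ vanishes near $0$, so we
  can write
  \[
    f=\epsilon A(u_--u_+),
  \]
  where $u_\pm$ are smooth, nondecreasing, and zero near $0$. Indeed,
  take for $u_+'$ a smooth majorant of $|f'|/(\epsilon A)$ that
  vanishes near $0$ and has nearly the same integral. By the claim,
  $u_\pm$ and $\delta$ can be made so small that $G_3<b$ and
  $a'\leq G_t\leq a''$ on $I_\pm$. On $[a',a'']$ we have $F=0$ and
  $\zeta=1$, and also $\int\kappa_+=\int\kappa_-$. Hence the integral
  of $\varphi+\eta-1$ below $G_t$ is
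  \[
    f(t)+\epsilon A\bigl(u_+(t)-u_-(t)\bigr)=0.
  \]
  So the graphs \eqref{eq:graphs} are balanced. They are horizontal
  for $t$ near $0$, they satisfy $\partial_tG_t\geq\delta$, and the
  area below $G_3$ is greater than $c_2s_2>\tilde a$.

  Extend this family to a smooth foliation of $(0,1)\times\T$ by
  graphs, horizontal for $s\leq a'$ and on a neighborhood of
  $\{s\geq b\}$. Let $G(s,\cdot)$ be the leaf that has area $s$ below
  it. Replace $G(s,w)$ and $\eta(s,w)$ by $G(s,Qw)$ and
  $\eta(s,Qw)$. This changes neither the areas nor the balance of the
  leaves, and for fixed $Q$ the new $\eta$ tends to $0$ with
  $\epsilon$. Define $h$ by
  \[
    h\Bigl(s,\int_0^w\partial_sG(s,w')\,dw'\Bigr)=\bigl(G(s,w),w\bigr).
  \]
  Both the argument of $h$ and the right hand side are diffeomorphisms
  of the annulus with Jacobian $\partial_sG$, so $h$ preserves
  area. It satisfies (1), and it is the identity outside a compact
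  subset of $(a,b)\times\T$. It sends the circle at height $s$ to the
  leaf $G(s,\cdot)$. Therefore $\int_0^s(\bar\varphi-1)=0$ whenever
  this leaf is balanced, and so for all $s\leq c_2s_2$. Finally
  $\int_0^1(\bar\varphi-1)=F(1)+\int\eta=0$.
\end{proof}

\subsubsection{Proof of Lemma \ref{lem:Move}}

We begin by deciding where the fronts will go. For each wall with
$e=e_\theta$ choose an auxiliary profile whose front lies in $(a,1)$,
in the gap immediately to the left of the front of that wall. List the
original and auxiliary profiles as $\varphi_1,\dots,\varphi_L$, in the
order of their fronts. Choose $a_l\geq a$ to the left of the front of
$\varphi_l$ and to the right of the earlier fronts. Let
$b_0\in(\tilde a,1)$ lie to the right of all these fronts. For
$l=1,\dots,L$ let $b_l'$ be the number given by Lemma
\ref{lem:Average} for $\varphi_l$, $a_l$ and $b_{l-1}$. Then choose
$b_l\in(b_l',1)$ and a profile $\psi_l$ with front in
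$(b_l',b_l)$. Put $\tilde r=b_L$.

We now treat $l=L,L-1,\dots,1$ in turn. Before step $l$ the current
twist has a wall $(\chi,\varphi_l,e)$, and each of its other walls
either has one of the profiles $\varphi_1,\dots,\varphi_{l-1}$ or has
its front in $(b_l,\tilde r)$. Let $e'$ be the element of
$\{e_y,e_\theta\}$ other than $e$, and let $v$ and $w$ be the
coordinates along $e$ and $e'$. On the region
$\Omega=\{a_l\leq s\leq b_l'\}$ the other walls act by constant
rational translations. Let $Q'$ be a multiple of $Q$ and of their
denominators, and take $\eta$, $h$ and $\bar\varphi_l$ from Lemma
\ref{lem:Average}, applied with $Q'$.

Define a new family of walls as follows.
\begin{itemize}
\item Replace $(\chi,\varphi_l,e)$ by $(\chi,\bar\varphi_l,e)$.
\item Add $(\chi/m,\psi_l,e')$.
\item If $e=e_\theta$, add also $(-\chi/m,\varphi_{l-1},e_y)$. In this
  case $\varphi_{l-1}$ is the auxiliary profile.
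\end{itemize}
The fronts are disjoint and $\alpha$ is unchanged. Let $\tau^{(m)}$ be
the resulting action. The function $\bar\varphi_l$ may fail the
negativity condition in the definition of a profile; we correct this
below.

Put
\[
  U(s,w)=\int_0^w\bigl((\varphi_l+\eta)(h(s,w'))-\bar\varphi_l(s)\bigr)\,dw'.
\]
The integrand has period $1/Q'$ and mean zero in $w'$. So $U$ is a
smooth function on the annulus, of period $1/Q'$ in $w$ and compactly
supported in $(a_l,b_l')\times\T$. Define
\[
  H_m(s,w,v)=\bigl(h(s,w),\,v+mU(s,w)\bigr),
\]
the remaining coordinates being fixed. This map preserves volume, is
supported in the interior of $\Omega$, and commutes with the
translations by $1/Q'$ in $v$ and in $w$. In particular it commutes
with $S_{1/Q}$, and on $\Omega$ it commutes with the translations
contributed by the unchanged walls.

Write $\chi(\Lambda)=p\Z$, where $\Lambda$ is the acting group. If
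$\chi(\gamma)=kp$, then on $\Omega$ the map $\tau^{(m)}(\gamma)$ is
the product of one of these translations and $A_m^k$, where
\[
  A_m(s,w,v)=\bigl(s,\,w+p/m,\,v+p\bar\varphi_l(s)\bigr).
\]
The map $H_mA_mH_m^{-1}$ sends $(h(s,w),v)$ to
\[
  \Bigl(h(s,w+p/m),\
  v+p\bar\varphi_l(s)+m\bigl(U(s,w+p/m)-U(s,w)\bigr)\Bigr).
\]
Since $h$ and $U$ do not depend on $m$, it converges in the $C^\infty$
topology, as $m\to\infty$, to
\[
  (s,w,v)\mapsto\bigl(s,\,w,\,v+p\varphi_l(s)+p\eta(s,w)\bigr).
\]
Outside a fixed compact subset of the interior of $\Omega$ we have
$H_m=\id$ and $\bar\varphi_l=\varphi_l$, and the added walls
contribute $O(1/m)$ in every $C^r$ norm. Taking first $\eta$ small and
then $m$ large, we make $H_m\tau^{(m)}H_m^{-1}$ as close as we like to
the current twist.

With $H_m$ now fixed, subtract from $\bar\varphi_l$ the derivative of
a very small nonnegative bump function, supported just to the right of
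$b_{l-1}$, where $\bar\varphi_l=1$. This keeps the approximation and
turns $\bar\varphi_l$ into a profile with front in $(b_{l-1},b_l')$.
We then have a twist of the form required for step $l-1$.

After step $1$ all the fronts lie in $(b_0,\tilde r)$. We take for $H$
the product of the $L$ conjugating maps, in the order in which they
were found. Each approximation is made after the earlier conjugating
maps have been fixed, so the total error is as small as we like.
\qed

\subsubsection{Enlarging the Core}

\begin{prop}\label{prop:Core}
  Let $\cT$ be a tower with action $\sigma$ and let $r<1$. Then
  $\sigma$ is a limit of actions $H\tilde\sigma H^{-1}$, where
  $\tilde\sigma$ is the action of a tower of size greater than $r$
  with the same subgroups and the same maps $J_u$ as $\cT$, and
  $H\in\diff_c(X)$ is the identity on the core of $\cT$.
\end{prop}

\begin{proof}
  We choose the new radii from the last level to the first. Take
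  $\tilde r_n\in(\max(r,r_n),1)$. Given $\tilde r_{i+1}$, compactness
  provides $\tilde a_i\in(a_i,1)$ with
  $\iota^{(i)}(X_{\tilde r_{i+1}})\subset X_{\tilde a_i}$. Let
  $\tilde r_i\geq r_i$ be given by Lemma \ref{lem:Move} for $\tau_i$,
  $a_i$ and $\tilde a_i$.

  We replace the twists in the opposite order. Suppose that each
  $\tau_j$ with $j<i$ has been replaced by a twist $\tilde\tau_j$ with
  fronts in $(\tilde a_j,\tilde r_j)$ and with the same $\alpha_j$.
  Let $Q$ be a common denominator for the values of the corresponding
  homomorphisms $\tilde\beta_j$. Apply Lemma \ref{lem:Move} with this
  $Q$ to approximate $\tau_i$ by $H\tilde\tau_iH^{-1}$.

  Let $\sigma'$ be the action of $\Gamma_{i+1}$ defined by the levels
  after $i$. The factor $P(\gamma)$ in \eqref{eq:star} is the same for
  $\tau_i\star\sigma'$ and $\tilde\tau_i\star\sigma'$. It is supported
  in $X_{a_i}$, so it commutes with $H$. Thus
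  \[
    H(\tilde\tau_i\star\sigma')(\gamma)H^{-1}
    =H\tilde\tau_i(\gamma)H^{-1}P(\gamma)
  \]
  is as close as we like to $(\tau_i\star\sigma')(\gamma)$. Both
  actions, and $H$ itself, are supported in $X_{\tilde r_i}$ and
  commute with $S_{1/Q}$. We may therefore apply \eqref{eq:lift} and
  the continuity of $\star$ at the levels $i-1,\dots,0$. We find that
  the current action of $\Gamma$ is approximated by a conjugate of the
  one in which $\tau_i$ is replaced by $\tilde\tau_i$.

  The conjugating map consists of a copy of $H$ in each cell of the
  tower formed by the first $i$ levels. In the coordinates of such a
  cell, the core of $\cT$ lies in $X_{a_i}$, where $H=\id$. After $n$
  steps we have the required tower, of size $\tilde r_n$, and we
  compose the $n$ conjugating maps as before.
\end{proof}

\subsubsection{Making Sectors Small}

For the last conjugation we use the quarter turns of Fayad, Saprykina
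and Windsor \cite{FSW}, cut off so as to have compact support.

\begin{lem}\label{lem:Small}
  Given $r<1$ and $\delta>0$ there are $h\in\diff_c(X)$ supported in
  $X_r$, an integer $L$, and a set $E\subset X_r$ with
  $\lambda(E)>r-\delta$, such that
  $\diam h(E\cap\Delta_{i,L})<\delta$ for $0\leq i<L$.
\end{lem}

\begin{proof}
  Cutting the circles and rescaling $s$ identifies $X_r$, up to a null
  set, with the cube $(0,1)^d$, in which we take $x_d=y$. The map from
  the cube to $X_r$ is uniformly continuous, so we may measure
  diameters in the cube. Fix a large integer $p$. For $1\leq i<d$ let
  $g_i$ act on $(x_i,x_{i+1})$, in each rectangle
  $(0,1)\times(\frac jp,\frac{j+1}p)$, by the rescaled quarter turn of
  the unit square, and let it fix the other coordinates. Then
  $g_1\cdots g_{d-1}$ sends each $\Delta_{i,p^d}$, up to a null set,
  onto a cube of side $1/p$.

  It suffices to show that each $g_i$ agrees, outside a set of
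  arbitrarily small measure, with a compactly supported volume
  preserving diffeomorphism of the cube. On the unit square minus its
  center consider the Hamiltonian that assigns to a point the area
  enclosed by the level curve of $\sin\pi x_1\sin\pi x_2$ through
  it. Its flow has period $1$ and commutes with the quarter turn,
  which is therefore its time $\pm\frac14$ map. Now multiply this time
  by a cut-off function of the Hamiltonian and of the other $d-2$
  coordinates.
\end{proof}

\subsection{Completing the Construction}

The three operations combine into the following inductive step.

\begin{prop}\label{prop:Step}
  Let $\cT$ be a tower with action $\sigma$, label $\ell$, core $C$
  and last subgroup $\Gamma_n$. Let $H\in\diff_c(X)$, let $N$ be an
  open subgroup and let $\epsilon>0$. There are a tower $\cT'$, with
  action $\sigma'$ and label $\ell'$, and $H'\in\diff_c(X)$ such that
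  $H'\sigma'H'^{-1}$ is as close as we like to $H\sigma H^{-1}$ and
  \begin{enumerate}
  \item $\cT'$ has size greater than $1-\epsilon$, and its last
    subgroup lies in $N\cap\Gamma_n$;
  \item $\ell'(H'^{-1}x)\subset\ell(H^{-1}x)$ for almost every
    $x\in H(C)$;
  \item there is a map $\omega$ from the labels of $\cT'$ to $M$ with
    $\dist(x,\omega\ell'(H'^{-1}x))<\epsilon$ outside a set of measure
    less than $\epsilon$.
  \end{enumerate}
\end{prop}

\begin{proof}
  Apply Proposition \ref{prop:Core} to get a tower of size greater
  than $1-\epsilon/2$ and a conjugating map $H_1$ that is the identity
  on $C$. From now on we keep the size greater than $1-\epsilon/2$.
  Let $\beta_0,\dots,\beta_{n-1}$ belong to the new tower. The
  subgroup
  \[
    N\cap\Gamma_n\cap\bigcap_{i<n}\beta_i^{-1}(\Z)
  \]
  is open, so it contains the last term of a chain \eqref{eq:chain}.
  Add levels by Lemma \ref{lem:Level}, using the restrictions of
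  $\chi_0,\chi_1,\dots$ in turn. If the last subgroup of the tower
  lies in $\Lambda_l$, then after the next level it lies in
  $\chi_l^{-1}(m\Z)\subset\Lambda_{l+1}$. We arrive at a tower $\cT''$
  whose last subgroup $\Gamma''$ lies in the subgroup displayed
  above. Let $\sigma''$ be its action and $r$ its size, and let $J_u$
  and $c$ refer to $\cT''$.

  The added levels have $\beta_i=0$. By \eqref{eq:core} and
  \eqref{eq:c}, $\Gamma''$ acts trivially on $J_o(X_r)$. Choose a
  representative $g_u$ of each $u\in\Gamma/\Gamma''$ and put
  $\Psi_u=J_uS_{c(g_u,o)}$, so that $\Psi_u=\sigma''(g_u)J_o$ on
  $X_r$. Then
  \[
    \sigma''(\gamma)\Psi_u=\Psi_{\gamma u}\quad\text{on }X_r.
  \]
  Choose $\delta<\epsilon/4$ so that each of the finitely many maps
  $HH_1\Psi_u$ sends subsets of $X_r$ of diameter less than $\delta$
  to sets of diameter less than $\epsilon$. Take $h$, $L$ and $E$ from
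  Lemma \ref{lem:Small}. Let $H_2$ be equal to $\Psi_uh\Psi_u^{-1}$ on
  each cell of $\cT''$ and to the identity elsewhere. It preserves
  every cell and commutes with $\sigma''$. Put $H'=HH_1H_2$. Then
  \[
    H'\sigma''H'^{-1}=HH_1\sigma''H_1^{-1}H^{-1},
  \]
  and the earlier choices make this as close as we like to
  $H\sigma H^{-1}$.

  There is an admissible homomorphism on $\Gamma$, because
  $N_k\neq\Gamma$ for large $k$. Use its restriction to $\Gamma''$ to
  add one more level, and call the result $\cT'$. We take $m$ so large
  that $H'\sigma'H'^{-1}$ is close to $H'\sigma''H'^{-1}$ and
  $L/q<\epsilon/4$.

  Property (1) holds by construction. Property (2) holds because $H_1$
  is the identity on $C$, $H_2$ preserves the cells of $\cT$, and
  $\ell'\subset\ell$ almost everywhere. For (3), recall that up to
  null sets the cells of $\cT'$ are the sets
  $J_u(\Delta_{j,q})=\Psi_u(\Delta_{j,q})$. All but at most $L$ of the
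  sectors $\Delta_{j,q}$ lie in a single $\Delta_{i,L}$. For these,
  the sets
  \[
    H'\Psi_u(E\cap\Delta_{j,q})=HH_1\Psi_uh(E\cap\Delta_{j,q})
  \]
  have diameter less than $\epsilon$, and their union has measure
  greater than $r-\delta-L/q>1-\epsilon$. Let $\omega$ pick a point in
  each nonempty one, and let it be arbitrary on the other labels.
\end{proof}

Start with a tower $\cT_0$ of height $0$, whose action is trivial, and
with $H_0=\id$. For $k\geq1$ obtain $(\cT_k,H_k)$ from
$(\cT_{k-1},H_{k-1})$ by Proposition \ref{prop:Step}, with $N=N_k$ and
$\epsilon=2^{-k}$. We make the approximations so good that the actions
$\rho_k=H_k\sigma_kH_k^{-1}$ converge to an action $\rho$ in the given
neighborhood of the trivial action.

Let $N_k'$ be the last subgroup of $\cT_k$ and let
$\pi_k=\ell_k\circ H_k^{-1}$. Hypotheses (1) and (2) of Lemma
\ref{lem:Isomorphism} hold almost everywhere on the image under $H_k$
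of the core of $\cT_k$, by \eqref{eq:core} and Proposition
\ref{prop:Step}(2). This set has measure greater than $1-2^{-k}$.
Hypothesis (3) is Proposition \ref{prop:Step}(3). Hence $\rho$ is
isomorphic to the odometer, and Theorem \ref{thm:General} is proved.

\section{Completions and RFRS Groups}
\label{sec:Examples}

To prove Theorem \ref{thm:Free} we exhibit the actions in question as
iterated adding machines.

\begin{proof}[Proof of Theorem \ref{thm:Free}]
  (1) The action is the odometer of a decreasing sequence $N_k$ that
  is cofinal among the normal subgroups whose quotient is a finite
  $p$-group, respectively a finite solvable group. Fix $k$. There is a
  chain $\Gamma=\Lambda_0\supset\dots\supset\Lambda_L=N_k$ in which
  $\Lambda_{l+1}$ is normal in $\Lambda_l$, of prime index $p_l$. In
  the first case $p_l=p$. Each $\Lambda_l$ is a free group or a
  surface group, so its abelianization is free abelian. Hence the map
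  $\Lambda_l\to\Z/p_l\Z$ lifts to $\xi:\Lambda_l\to\Z$, and
  $\chi_l=\xi/p_l$ satisfies $\chi_l^{-1}(\Z)=\Lambda_{l+1}$. The
  subgroup $\chi_l^{-1}(p_l^j\Z)$ contains the subgroup generated by
  the commutators and the $p_l^{j+1}$th powers in $N_k$. The latter is
  normal in $\Gamma$, and its quotient is again a finite $p$-group,
  respectively a finite solvable group. So $\chi_l$ is admissible.

  (2) Put $N_1=\Gamma$ and
  \[
    N_{k+1}=\bigcap_{\xi\in\Hom(N_k,\Z)}\xi^{-1}(k!\,\Z).
  \]
  These are normal subgroups of finite index. Let $\Lambda$ contain
  some $N_k$, let $\xi\in\Hom(\Lambda,\Z)$ and let $m\in\N$. Then
  $\xi^{-1}(m\Z)$ contains $N_{j+1}$ for all $j\geq\max(k,m)$. Thus
  every nonzero homomorphism from an open subgroup to $\Q$ is
  admissible. Running through a basis of $\Hom(N_k,\Z)$, divided by
  $k!$, we pass from $N_k$ to $N_{k+1}$ by steps as in
  \eqref{eq:chain}.

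  Let $G_i$ be the subgroups in the definition of RFRS and let
  $m=[G_i:G_{i+1}]$. Then $G_{i+1}$ contains the intersection of the
  $\xi^{-1}(m\Z)$, where $\xi$ runs through a basis of
  $\Hom(G_i,\Z)$. By induction every $G_i$ is open, so
  $\bigcap N_k$ is trivial. Therefore the indices of the $N_k$ tend to
  infinity and the odometer is free.
\end{proof}

Grigorchuk's torsion-free group of intermediate growth \cite{Gr} is
covered by (2). It is generated by four permutations of $\Z^\N$,
written out in \cite[\S1.1]{Na}, and each of its elements has the form
\[
  (l_i)_{i\geq1}\mapsto
  \bigl(l_i+f_i(l_1\bmod2,\dots,l_{i-1}\bmod2)\bigr)_{i\geq1}.
\]
Let $G_i$ be the kernel of the induced action on $(\Z/2^i\Z)^i$. On
$G_i$ the finitely many values of $f_1,\dots,f_{i+1}$ are
homomorphisms to $\Z$, and their common kernel lies in $G_{i+1}$.
Since $\bigcap G_i$ is trivial, the group is RFRS.

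\section{Solvability}

An odometer on whose finite levels $\Gamma$ acts through solvable
groups is a factor of the action on the prosolvable completion. So one
half of Theorem \ref{thm:Solvable} follows from Theorem
\ref{thm:Free}. The other half follows from the next proposition,
which holds for all finitely generated groups. Its proof is a $C^2$
form of the contraction of commutators used by Ghys \cite{Gh}.

\begin{prop}
  Let $M$ be closed, and let $\Gamma$ act transitively on a finite set
  $Z$ through a non-solvable permutation group. No action on $M$ that
  is sufficiently $C^2$-close to the trivial action has $Z$ as a
  factor.
\end{prop}

\begin{proof}
  The image of $\Gamma$ has a nontrivial perfect subgroup. Let
  $x_1,\dots,x_n$ generate it, and write $x_i=w_i(x_1,\dots,x_n)$,
  where the words $w_i$ are products of commutators. Choose lifts
  $\gamma_{i,0}\in\Gamma$ of the $x_i$ and put
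  $\gamma_{i,k+1}=w_i(\gamma_{1,k},\dots,\gamma_{n,k})$. Every
  $\gamma_{i,k}$ acts on $Z$ as $x_i$.

  Embed $M$ in a Euclidean space. For an action $\rho$ let
  $\delta_j(k)$ be the largest $C^j$ norm of the vector valued
  functions $\rho(\gamma_{i,k})^{\pm1}-\id$. Below, $C$ denotes
  constants that depend only on $M$ and the words $w_i$. Suppose that
  $\delta_1(k)\leq1$, and write $\rho(\gamma_{i,k+1})^{\pm1}$ as the
  product $g_1\cdots g_L$ of the maps $\rho(\gamma_{j,k})^{\pm1}$
  prescribed by $w_i^{\pm1}$. Then
  \[
    g_1\cdots g_L-\id=\sum_l(g_l-\id)\circ g_{l+1}\cdots g_L.
  \]
  The chain rule gives $\delta_2(k+1)\leq C\delta_2(k)$. By the mean
  value theorem the right hand side differs from $\sum_l(g_l-\id)$ by
  at most $C\delta_0(k)\delta_1(k)$. Applied to the product
  $g_lg_l^{-1}$, the same argument gives this bound for
  $(g_l-\id)+(g_l^{-1}-\id)$. All exponent sums of $w_i$ vanish, so
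  $\delta_0(k+1)\leq C\delta_0(k)\delta_1(k)$.

  Put $P_k=\delta_0(k)\delta_2(k)$. The interpolation inequality
  $\delta_1(k)\leq CP_k^{1/2}$ now yields
  \[
    P_{k+1}\leq CP_k^{3/2}.
  \]
  If $\rho$ is close enough to the trivial action, then $P_0$ is so
  small that $P_k$ decreases to $0$, and $\delta_1(k)\leq1$ at every
  step. Hence $\rho(\gamma_{i,k})\to\id$ uniformly. Since these maps
  preserve $\mu$, we get
  $\mu(\rho(\gamma_{i,k})A\,\triangle\,A)\to0$ for every measurable
  set $A$.

  Suppose $\pi:M\to Z$ were a factor map. Choose $i$ and $z\in Z$ with
  $x_iz\neq z$. The set $A=\pi^{-1}(z)$ has measure $1/|Z|$ and, up to
  a null set, is disjoint from $\rho(\gamma_{i,k})A$ for every
  $k$. This is a contradiction.
\end{proof}

\end{document}
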